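\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hom}{Hom}

\newcommand{\BR}{{\bf R}}
\newcommand{\BC}{{\bf C}}
\newcommand{\RP}{{\bf RP}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
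\newcommand{\fm}{\mathfrak m}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cM}{\mathcal M}

\title[Smooth $\SL(n,\BR)$-actions above dimension $n$]{Smooth actions of $\SL(n,\BR)$ above dimension $n$: classification and sharp linearization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth actions of $\SL(n,\BR)$, $n\geq 3$, on closed manifolds of dimension at most $2n-3$. For $n \neq 4$ we also classify those with a fixed point up to dimension $2n-1$. This extends theorems of Fisher--Melnick and Son. The main step is to prove that a smooth action of $\SL(n,\BR)$ in dimension less than $n^2-1$ is smoothly linearizable at every fixed point. This bound is optimal for every $n$, and it comes from a linearization criterion valid for all connected semisimple Lie groups with finite center.
\end{abstract}

\maketitle

\section{Introduction}

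\subsection{Classification of $\SL(n,\BR)$-actions}

Let $n\geq 3$; \emph{smooth} will always mean $C^\infty$. Uchida described the real-analytic actions of $\SL(n,\BR)$ on ${\bf S}^n$ in \cite{U1}, and on ${\bf S}^m$ for $5\leq n\leq m\leq 2n-2$ in \cite{U2}. Fisher and Melnick \cite{FM}, motivated by the Zimmer Program, classified the smooth actions on all closed $n$-manifolds. Son \cite{Son} then treated the dimensions $n\leq m\leq 2n-3$, for analytic actions and for smooth actions without fixed points. She left open the case of smooth actions with a fixed point, because no smooth linearization theorem was available for $m>n$.

We settle that case, in a larger range of dimensions, and obtain the following classification.

\smallskip
{\bf Theorems \ref{thm:nofixed} and \ref{thm:fixed}.}
\emph{Let $G=\SL(n,\BR)$, $n\geq3$, act smoothly and nontrivially on a closed connected $m$-manifold $M$. Up to the automorphism $g\mapsto (g^{-1})^t$, the following hold.}
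\begin{enumerate}
\item \emph{If $G$ has a fixed point and $m\leq 2n-1$ (or $m\leq5$, when $n=4$), then the action comes from Construction I.}
\item \emph{If $G$ has no fixed point and $m\leq 2n-3$, then the action comes from Construction I, II, or III, or $M$ is a finite cover of a flag variety of dimension $2n-3$.}
\end{enumerate}
\smallskip

The constructions are in Section \ref{subsec:constructions}. Each starts from an $\BR^*$-action on a smaller manifold, that is, from a flow and a commuting involution. Construction I gives bundles over $\RP^{n-1}$ and their blow-downs. Construction II gives bundles over the Grassmannian of $2$-planes, and Construction III is special to $n=4$. In each case the input is a complete invariant of the action (Proposition \ref{prop:unique}). Both statements fail one dimension higher (Remark \ref{rem:sharp}).

Most of part (2) is due to Son \cite[Thm 1.1]{Son}. We include a proof because it is short, and because our list contains actions that we do not find in the arXiv version of her paper. These are the actions of $\SL(4,\BR)$ having an open orbit with stabilizer locally isomorphic to $\SP(4,\BR)$, and the transitive actions on $\mathcal F^n_{1,n-1}$, $n\geq4$, and $\mathrm{Gr}(3,6)$.

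\subsection{Linearization}

An action of a connected Lie group is \emph{smoothly linearizable} at a fixed point $x$ if a germ of diffeomorphism $(M,x)\to(T_xM,0)$ carries the generating vector fields to their linear parts. For semisimple groups, formal linearizability is due to Hermann \cite{He}, and linearizability of analytic actions to Guillemin--Sternberg \cite{GS} and Kushnirenko \cite{Ku}. Cairns and Ghys \cite{CG} linearized $C^k$ actions of $\SL(n,\BR)$ in dimension $n$, and found a nonlinearizable smooth action of $\SL(3,\BR)$ on $\BR^8$. Son asked whether linearization persists for $m<2n-2$, and suggested that the counterexample should extend to $\BR^{n^2-1}$ \cite[Question 2.5]{Son}. For smooth actions we determine the exact threshold.

\smallskip
{\bf Theorem \ref{thm:sharp}.}
\emph{Let $n\geq3$. Every smooth action of $\SL(n,\BR)$ on an $m$-manifold is smoothly linearizable at each of its fixed points if and only if $m<n^2-1$.}
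\smallskip

The positive half is a consequence of a general criterion.

\smallskip
{\bf Theorem \ref{thm:criterion}.}
\emph{Let a connected semisimple Lie group $G$ with finite center act smoothly on $M$, fixing $x$. Suppose that, for every $v\in T_xM$ with closed orbit, the identity component of $G_v$ has no nontrivial continuous homomorphism to $\BR$. Then the action is smoothly linearizable at $x$.}
\smallskip

The proof is by induction on the dimension of the stabilizer. After rescaling, the inductive hypothesis provides equivariant maps near the minimal vectors. These are patched together over dyadic scales, and then extended along the gradient flow of the norm of the moment map. A trajectory that never comes near the minimal vectors contracts exponentially, so that flat errors can be integrated along it.

Integrating flat errors along a contraction goes back to Sternberg \cite{St}. The use of this gradient flow in invariant theory is due to Kirwan, Ness, and Neeman; see \cite{Ne}. M\u{a}rcu\c{t} and Zeiser \cite{MZ} used a retraction of the same kind to compute flat Poisson cohomology for $\fsl(2,\BC)$. The induction is modeled on Luna's slice theorem \cite{Lu}, and the trace computation that produces the bound $n^2-1$ is in the manner of Andreev--Vinberg--Elashvili \cite{AVE}.

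\subsection{Remaining questions}

Our argument uses infinite jets, so it does not answer Son's question for $C^k$ actions with $k$ finite. We do not know whether the hypothesis of Theorem \ref{thm:criterion} is necessary for every smooth action with the given isotropy representation to be linearizable. Nor do we address the conjecture of \cite{FM} on actions of lattices, a real-analytic version of which is proved by Rodriguez Hertz and Wang in \cite{RHW}.

\section{Linearization at fixed points}

Until Section \ref{subsec:bound}, $G$ is any connected semisimple Lie group with finite center. Fix a Cartan involution $\theta$, with decomposition $\fg=\fk\oplus\fp$ and maximal compact subgroup $K$. Each finite-dimensional real $G$-module is given an inner product for which $\fk$ is skew and $\fp$ is symmetric.

\begin{defn}
A finite-dimensional $G$-module $W$ is \emph{admissible} if, whenever $Gw$ is closed in $W$, the group $G_w^0$ has no nontrivial continuous homomorphism to $\BR$.
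\end{defn}

Adding a trivial summand preserves admissibility. If $\fg_w$ is $\theta$-stable, the condition on $G_w^0$ says that the center of $\fg_w$ lies in $\fk$.

\begin{thm}\label{thm:criterion}
A smooth $G$-action is smoothly linearizable at every fixed point whose isotropy representation is admissible.
\end{thm}

\subsection{Minimal vectors}\label{subsec:minimal}

Let $H\leq G$ be closed, connected, and $\theta$-stable, with the center of $\fh$ contained in $\fk$. Put $C=H\cap K$, a connected maximal compact subgroup of $H$. The group $H$ is the product of a semisimple group and a central torus contained in $C$, so finite-dimensional $H$-modules are completely reducible.

For an $H$-submodule $N$ of a $G$-module, define $\mu:N\to\fh\cap\fp$ by
$$\langle\mu(y),X\rangle=\langle Xy,y\rangle \qquad (X\in\fh\cap\fp),$$
using the Killing form on the left. Put $\cM=\mu^{-1}(0)$, the cone of \emph{minimal vectors}. We use three standard facts.

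\begin{enumerate}
\item[(M1)] An $H$-orbit in $N$ is closed if and only if it meets $\cM$, and it then meets $\cM$ in a single $C$-orbit. Points of $\cM$ have $\theta$-stable stabilizer algebras \cite{RS}.
\item[(M2)] Let the components of $\pi:N\to\BR^d$ generate the algebra of $H$-invariant polynomials. Each fiber of $\pi$ meets $\cM$ in finitely many $C$-orbits.
\item[(M3)] Let $w$ have closed orbit in a $G$-module $W$, with $G_w^0=H$. Then $\fg w$ has an $H$-invariant complement $N$ in $W$ such that, if $v\in N$ has closed $H$-orbit, then $G(w+tv)$ is closed for all small $t$.
\end{enumerate}

For (M2), recall that a real orbit is closed exactly when its complexification is, and that the real points of a complex orbit form finitely many real orbits \cite{BHC,Bi}. A complex fiber of $\pi$ contains only one closed orbit, so (M1) applies. Fact (M3) follows from the same comparison and Luna's slice theorem \cite{Lu}, according to which the slice map sends closed orbits to closed orbits over a Zariski neighborhood of $0\in N\otimes\BC$.

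\subsection{Formal linearization along a fixed set}

The induction requires local actions. A \emph{$(\fg,C)$-germ} is a germ of manifold $(M,x)$, together with a smooth $C$-action fixing $x$ and a $C$-equivariant linear map $X\mapsto X^M$ from $\fg$ to germs of vector fields. This map must extend the infinitesimal $C$-action and satisfy $[X^M,Y^M]=-[X,Y]^M$. We define $(\fh,C)$-germs in the same way. A map $\Phi$ from $M$ to a $\fg$-module is \emph{equivariant} if $X^M\Phi=X\cdot\Phi$ for all $X\in\fg$. An object is \emph{flat} along a set if all its derivatives vanish there.

The next lemma adapts arguments of Stowe \cite{Sto} and Hermann \cite{He}.

\begin{lemma}\label{lem:formal}
Let $H$ and $C$ be as above. Let $(M,x)$ be an $(\fh,C)$-germ whose vector fields all vanish at $x$, and put $T=T_xM$.
\begin{enumerate}
\item The common zero set $P$ of the vector fields is a submanifold, and $T_xP=T^{\fh}$.
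\item There is a $C$-equivariant chart $\kappa:(M,x)\to(T,0)$, with $d_x\kappa=\mathrm{Id}$, in which each $X^M$ differs from its linear part by a field flat along $T^{\fh}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By restricting to the fixed submanifold of the central torus, we may assume $\fh$ is semisimple. In a chart with values in $T$, define $f(y)\in\Hom(\fh,T)$ by $f(y)(X)=X^M(y)$. The bracket relations say that $\delta_yf(y)=0$, where
$$(\delta_yc)(X,Y)=D_yX^M\,c(Y)-D_yY^M\,c(X)-c([X,Y]).$$
By Whitehead's lemma, $\ker\delta_0=\operatorname{im}d_0f$. Choose a complement $R$ to this subspace. For small $y$, the map $\delta_y$ is injective on $R$, so $f(y)\in R$ implies $f(y)=0$. Thus $P=f^{-1}(R)$ near $0$. As $f$ is transverse to $R$ at $0$, this is a submanifold, with tangent space $\ker d_0f=T^{\fh}$.

(2) Let $\fs=[\fh,\fh]$. On a small $C$-invariant neighborhood of $x$, let $J$ be the ideal of functions vanishing at $x$, and $I_j$ the ideal of functions vanishing to order $j$ along $P$. The quotient $I_j/I_{j+1}$ is the space of sections of a vector bundle over $P$, and $\fs$ acts on it fiberwise. There are only finitely many $\fs$-modules of a given dimension, so this quotient is annihilated by an ideal of finite codimension in $U(\fs)$. The same is then true of each $J/I_j$, which is therefore a semisimple $\fs$-module. Hence we can lift the identity of $T^*$ successively through the surjections
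$$T^*=J/J^2\longleftarrow J/I_2\longleftarrow J/I_3\longleftarrow\cdots$$
as a map of $\fs$-modules.

Borel's lemma now gives a chart $\kappa$, tangent to the identity, that is $\fs$-equivariant up to terms flat along $P$. Averaging over $C$ preserves these properties. Since $\fh=\fs+\operatorname{Lie}C$, the averaged chart is $\fh$-equivariant up to such terms. In particular $\kappa(P)\subset T^{\fh}$, and $\kappa(P)$ is a neighborhood of $0$ in $T^{\fh}$ by (1).
\end{proof}

\subsection{A smooth slice theorem}

Theorem \ref{thm:criterion} is the case $w=0$ of the following.

\begin{prop}\label{prop:slice}
Let $W$ be admissible, and let $w\in W$ have closed orbit and $\theta$-stable stabilizer algebra $\fh$. Put $H=G_w^0$ and $C=H\cap K$. Let $(M,x)$ be a $(\fg,C)$-germ such that the stabilizer algebra of $x$ is $\fh$, and
$$T_xM/\fg x\cong W/\fg w$$
as $\fh$-modules. Then there is an equivariant germ of diffeomorphism $(M,x)\to(W,w)$.
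\end{prop}

\begin{proof}
We use induction on $\dim\fh$, for all admissible $W$ at once. By admissibility, $H$ is as in Section \ref{subsec:minimal}.

\smallskip
\emph{Step 1: A normal form up to flat terms.}
Take $N$ as in (M3), and write $N=N_0\oplus N_1$ as $H$-modules, with $N_0=N^H$. Let $\fm$ be an $H$-invariant complement to $\fh$ in $\fg$. We use coordinates
$$u=(Y,z)\in\fm\times N_0,\qquad y\in N_1,$$
with $u$ small, for the point $[\exp Y,z+y]$ of $G\times_HN$. The group $C$ acts linearly in these coordinates.

Let $\lambda_Y$ be the left-trivialized differential of $\exp$ at $Y$. For $X\in\fg$, write
\begin{equation}\label{eq:decomp}
\Ad(\exp(-Y))X=\lambda_Y(\xi)+A,\qquad \xi\in\fm,\quad A\in\fh.
\end{equation}
The vector field of $X$ on $G\times_HN$ is then $X^0=(\xi,0,Ay)$. It commutes with dilations of $y$ and with translations of $z$. The map
$$\Phi_0(u,y)=\exp(Y)(w+z+y)\in W$$
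is equivariant for the fields $X^0$, and is a local diffeomorphism at the origin.

Identify $T_xM$ with $\fg x\oplus N$, and take $\kappa$ from Lemma \ref{lem:formal}. Parametrize $M$ near $x$ by
$$(u,y)\longmapsto\exp(Y)\,\kappa^{-1}(z+y),$$
where $\exp(Y)$ denotes the time-one map of $Y^M$. This parametrization is $C$-equivariant. For $A\in\fh$, the field $A^M$ at $\kappa^{-1}(z+y)$ is $Ay$ plus a term flat along $\{y=0\}$. So \eqref{eq:decomp} shows that, in these coordinates,
\begin{equation}\label{eq:flat}
X^M-X^0\ \text{ is flat along }\{y=0\},\qquad X\in\fg.
\end{equation}

If $N_1=0$, we are done; this includes the case $\fh=0$. Otherwise it suffices to find a map $\Phi$, equivariant for the fields $X^M$, such that $\Phi-\Phi_0$ is flat along $\{y=0\}$. From now on $\mu$, $\cM$, and $\pi$ refer to the $H$-module $N_1$. We put $\nu(y)=\mu(y)/|y|^2$ for $y\neq0$.

\smallskip
\emph{Step 2: Rescaling and the inductive hypothesis.}
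Introduce a real parameter $s$. On each level $s\neq0$, let $X^\sharp$ be the pullback of $X^M$ by $(u,y)\mapsto(u,sy)$. If $X^M-X^0$ has components $(a,b)$, then
$$X^\sharp=X^0+\bigl(a(u,sy),\,s^{-1}b(u,sy)\bigr),$$
with zero $s$-component. By \eqref{eq:flat}, $X^\sharp$ extends smoothly to a neighborhood of $\{0\}\times N_1\times\{0\}$ in $(u,y,s)$-space, and $X^\sharp-X^0$ is flat along $\{s=0\}$. Put
$$\Psi_0(u,y,s)=\bigl(\Phi_0(u,sy),\,\pi(y)\bigr)\in W\oplus\BR^d.$$
This map is $C$-equivariant, and equivariant for the fields $X^0$. Hence it is equivariant for the fields $X^\sharp$ up to terms flat along $\{s=0\}$.

\smallskip
\noindent{\bf Claim.} \emph{For each $v\in\cM\setminus\{0\}$ there is a smooth map $\Psi_v$, defined near $\{0\}\times Cv\times\{0\}$ and equivariant for the fields $X^\sharp$, such that $\Psi_v-\Psi_0$ is flat along $\{s=0\}$.}
\smallskip

The stabilizer algebra of $p=(0,v,0)$ is $\fh_v$. It is $\theta$-stable by (M1), and it is smaller than $\fh$ because $N_1^H=0$. Take $t>0$ small and put $w'=w+tv$. Then $Gw'$ is closed by (M1) and (M3). A dilation followed by $\Phi_0$ identifies the germ of the fields $X^0$ at $(0,v)$ with $(W,w')$. Since $X^\sharp$ and $X^0$ have the same jets at $p$, the inductive hypothesis applies to the fields $X^\sharp$ at $p$ and the point $(w',0)\in W\oplus\BR$.

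The germ at $p$ is therefore isomorphic to that of a model $G\times_{H'}N'$, as in Step 1. The function $s$ is invariant. Its differential at $p$ is a nonzero $H'$-invariant linear form that kills the orbit directions, so it is nonzero on some vector of $(N')^{H'}$. Translation along this vector commutes with the action and is transverse to $\{s=0\}$. Projecting along it gives coordinates $(q,s)$ near $p$, with $q\in\{s=0\}$, in which the fields $X^\sharp$ are independent of $s$.

In these coordinates, every coefficient of the Taylor series $\sum_l\Psi^{(l)}(q)s^l$ of $\Psi_0$ is exactly equivariant. So is the Borel sum
$$\Psi_v(q,s)=\sum_l\Psi^{(l)}(q)\,s^l\rho(s/\varepsilon_l).$$
Here $\rho$ is a bump function equal to $1$ near $0$, and $\varepsilon_l\to0$ fast enough for the sum to converge smoothly near $p$. Now average $\Psi_v$ over $C_v$, restrict it to a slice at $p$ for the $C$-action, and extend it $C$-equivariantly. Near $p$ the extension agrees with the averaged map, because the latter is equivariant for $\operatorname{Lie}C$. The extension thus has the required properties near the whole $C$-orbit, and the claim is proved.

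\smallskip
\emph{Step 3: Patching near the minimal vectors.}
From here on, a smooth function on an open subset of $\{y\neq0\}$ is called \emph{flat} if each of its derivatives is $O(|y|^l)$, uniformly, for every $l$. We will show that for all small $\varepsilon>0$ there is a map $\Phi_1$ on
$$\Omega=\{|u|<\varepsilon,\ 0<|y|<\varepsilon,\ |\nu(y)|<3\varepsilon\},$$
equivariant for the fields $X^M$, with $\Phi_1-\Phi_0$ flat. If $\cM=\{0\}$, then $\Omega$ is empty for small $\varepsilon$, and there is nothing to prove.

Otherwise, write $\Psi_v=(\Phi_v,\pi_v)$. By (M2), we can choose a relatively compact open neighborhood $U_v$ of $Cv$ in $N_1\setminus\{0\}$ such that $\Psi_v$ is defined near $\{0\}\times\overline{U_v}\times\{0\}$ and
$$\pi(v)\notin\pi(\cM\cap\partial U_v).$$
Choose a smooth function $\psi_v\geq0$ on $\BR^d$, equal to $1$ near $\pi(v)$ and to $0$ near $\pi(\cM\cap\partial U_v)$. Define
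$$\chi_v(u,y,s)=\begin{cases}\psi_v(\pi_v(u,y,s))&y\in U_v,\\0&y\notin U_v.\end{cases}$$
For small $\varepsilon$, this function is smooth on the set where $|u|<\varepsilon$, $|s|<\varepsilon$, and $|\nu(y)|<3\varepsilon$. It is invariant there under the fields $X^\sharp$, and each of its derivatives is bounded. By compactness, there is a finite set $\mathcal V\subset\cM\setminus\{0\}$ such that, for small $\varepsilon$, we have $\sum_{v\in\mathcal V}\chi_v\geq1$ on the part of this set where $1\leq|y|\leq2$.

On $\Omega$, define
$$\Phi_1(u,y)=\frac{\sum_{v,j}(\chi_v\Phi_v)(u,2^jy,2^{-j})}{\sum_{v,j}\chi_v(u,2^jy,2^{-j})},$$
summing over $v\in\mathcal V$ and the integers $j$ with $2^{-j}<\varepsilon$. Only terms with $2^{-j}$ comparable to $|y|$ are nonzero, and the denominator is at least $1$. By the definition of $X^\sharp$, the weights are invariant, and the maps $\Phi_v(u,2^jy,2^{-j})$ are equivariant, for the fields $X^M$. Hence $\Phi_1$ is equivariant.

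By the claim, every derivative of $\Phi_v(u,2^jy,2^{-j})-\Phi_0(u,y)$ is $O(2^{-jl})$ for all $l$ on the support of its weight. Each derivative of the weights grows at most like a power of $2^j$. Thus $\Phi_1-\Phi_0$ is flat.

\smallskip
\emph{Step 4: Extension along the gradient flow.}
By Sard's theorem, we may fix $\varepsilon$ as in Step 3 so that $\varepsilon^2$ is a regular value of $|\nu|^2$ on the unit sphere of $N_1$. Choose smooth functions $\eta,\zeta:[0,\infty)\to[0,1]$ such that
\begin{itemize}
\item $\eta=1$ on $[0,2\varepsilon]$, and $\eta$ is supported in $[0,3\varepsilon)$;
\item $\zeta=0$ on $[0,\varepsilon/2]$, and $\zeta=1$ on $[\varepsilon,\infty)$.
\end{itemize}
Regard both as functions of $|\nu(y)|$. Put
$$\Phi_2=\Phi_0+\eta\,(\Phi_1-\Phi_0),\qquad \beta(u,y)=-\zeta\Ad(\exp Y)\nu(y)\in\fg,$$
and define a vector field $Z$ by $Z(p)=\beta(p)^M(p)$. By \eqref{eq:decomp} and \eqref{eq:flat},
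$$Z=\zeta\,(Z_0+\text{a flat field}),\qquad Z_0=(0,0,-\nu(y)y).$$

We use the cylindrical coordinates $(u,\log|y|,y/|y|)$, with the product metric. Flatness has the same meaning in these coordinates. For small $u$ and $y$, the map $\beta$ and the fields $X^M$ and $Z$ have bounded derivatives of every order. The definition of $\mu$ gives $Z_0\log|y|=-|\nu|^2$, and shows that the spherical component of $Z_0$ is $-\frac14\operatorname{grad}|\nu|^2$. Put $c=\varepsilon^2/8$. If $\delta$ is small enough, then on
$$D=\{y\neq0,\ |u|+|y|/c<\delta\}$$
we have
$$Z\log|y|\leq-c\,\zeta,\qquad |Zu|\leq\zeta\,|y|,\qquad Z|\nu|^2<0\ \text{ where }|\nu|=\varepsilon.$$
The first two inequalities show that $|u|+|y|/c$ does not increase along $Z$. So the flow $\varphi_t$ of $Z$ is defined on $D$, and preserves it, for all $t\geq0$. By the third, $\{|\nu|\leq\varepsilon\}$ is forward invariant. Also, if $|\nu|\geq\varepsilon$ along $\varphi_{[0,t]}(p)$, then
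\begin{equation}\label{eq:decay}
|y(\varphi_tp)|\leq e^{-ct}\,|y(p)|.
\end{equation}

The error $\mathcal E=Z\Phi_2-\beta\cdot\Phi_2$ is flat, and it vanishes where $|\nu|\leq2\varepsilon$. Let $\gamma_t(p)\in\GL(W)$ solve $\dot\gamma_t=\beta(\varphi_tp)\gamma_t$ with $\gamma_0=\mathrm{Id}$, and set
\begin{equation}\label{eq:Phi}
\Phi(p)=\lim_{t\to\infty}\gamma_t(p)^{-1}\Phi_2(\varphi_tp)=\Phi_2(p)+\int_0^\infty\gamma_t(p)^{-1}\mathcal E(\varphi_tp)\,dt.
\end{equation}
By Gronwall's inequality, the derivatives of $\varphi_t$ and $\gamma_t^{-1}$ of any fixed order grow at most exponentially in $t$, uniformly in $p$. Whenever $\varphi_tp$ is in the support of $\mathcal E$, forward invariance of $\{|\nu|\leq\varepsilon\}$ shows that \eqref{eq:decay} holds. So for each $r$ there is a constant $a_r$ such that, for every $l$, the derivatives of order $r$ of the integrand are
$$O\bigl(e^{(a_r-cl)t}\,|y(p)|^l\bigr).$$
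Hence $\Phi$ is smooth on $D$, and $\Phi-\Phi_0$ is flat. Moreover $\Phi=\Phi_1$ where $|\nu|<\varepsilon$. From \eqref{eq:Phi} we get $\Phi(\varphi_tp)=\gamma_t(p)\Phi(p)$, so $Z\Phi=\beta\cdot\Phi$.

\smallskip
\emph{Step 5: Equivariance.}
Define $\omega:D\to\Hom(\fg,W)$ by $\omega(X)=X^M\Phi-X\cdot\Phi$. It is flat, and it vanishes where $|\nu|<\varepsilon$. For $X\in\fg$, put $b_X=[\beta,X]+X^M\beta$. This is a bounded $\fg$-valued function, and $[Z,X^M]=-b_X^M$ pointwise. Using $Z\Phi=\beta\cdot\Phi$, we compute
\begin{align*}
Z\omega(X)&=X^M(\beta\cdot\Phi)-b_X^M\Phi-X\beta\cdot\Phi\\
&=\beta\cdot\omega(X)-\omega(b_X).
\end{align*}
Along each trajectory, $\omega$ thus satisfies a linear differential equation with bounded coefficients. So for some constant $a$,
$$|\omega(p)|\leq e^{at}\,|\omega(\varphi_tp)|\qquad(t\geq0).$$
If the trajectory of $p$ meets $\{|\nu|<\varepsilon\}$, this gives $\omega(p)=0$. If not, then \eqref{eq:decay} holds for all $t$, and $|\omega(\varphi_tp)|=O(e^{-clt})$ for every $l$. Again $\omega(p)=0$.

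Thus $\Phi$ is equivariant on $D$. Since $\Phi-\Phi_0$ is flat, $\Phi$ extends smoothly across $\{y=0\}$, with the same jets as $\Phi_0$. The extension is the required diffeomorphism germ.
\end{proof}

\subsection{The optimal dimension for $\SL(n,\BR)$}\label{subsec:bound}

\begin{lemma}\label{lem:trace}
If $\tr_V(X^2)<\tr_{\fg}(\ad X)^2$ for all nonzero $X\in\fp$, then the $G$-module $V$ is admissible.
\end{lemma}

\begin{proof}
By (M1), it suffices to consider minimal vectors $v$, for which $\fg_v$ is $\theta$-stable. Let $X\in\fp$ be central in $\fg_v$. It has real eigenvalues on $V$, and $\fg v\cong\fg/\fg_v$ is an invariant subspace. Hence
$$\tr_V(X^2)\geq\tr_{\fg/\fg_v}(\ad X)^2=\tr_{\fg}(\ad X)^2,$$
which forces $X=0$.
\end{proof}

For the rest of the paper, $G=\SL(n,\BR)$ with $n\geq3$, $K=\SO(n)$, and $\theta(g)=(g^{-1})^t$. The \emph{index} $\iota(V)$ of a $G$-module is defined by $\tr_V(X^2)=\iota(V)\tr(X^2)$. It is additive, and $\iota(\fg)=2n$. A nontrivial irreducible module has index at least $1$, with equality only for $\BR^n$ and its dual. Up to duality, the nontrivial irreducible modules of dimension less than $n^2-1$ are the following \cite{AVE}.
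$$\begin{array}{c|cccccc}
V&\BR^n&\Lambda^2\BR^n&S^2\BR^n&\Lambda^3\BR^6&\Lambda^3\BR^7&\Lambda^3\BR^8\\ \hline
\dim V&n&n(n-1)/2&n(n+1)/2&20&35&56\\
\iota(V)&1&n-2&n+2&6&10&15
\end{array}$$

\begin{thm}\label{thm:sharp}
If $m<n^2-1$, every smooth action of $\SL(n,\BR)$ on an $m$-manifold is smoothly linearizable at each fixed point. For every $m\geq n^2-1$, there is a smooth action on $\BR^m$, fixing $0$, that is not even $C^1$-linearizable there.
\end{thm}

\begin{proof}
Let $\dim V<n^2-1$. By Theorem \ref{thm:criterion} and Lemma \ref{lem:trace}, the first assertion follows once we show $\iota(V)<2n$. We name summands up to duality.

If the only nontrivial summands of $V$ are $\BR^n$ and $\Lambda^2\BR^n$, then $\iota(V)\leq\frac2n\dim V<2n$. If $S^2\BR^n$ occurs, its complement has dimension at most $(n^2-n-4)/2$. The complement then consists of trivial summands and fewer than $n-2$ copies of $\BR^n$, so $\iota(V)<2n$. If $\Lambda^3\BR^n$ occurs, with $n=6,7,8$, its complement has dimension at most $14$, $12$, $6$, respectively. Then $\iota(V)$ is at most $8$, $11$, $15$, which is again less than $2n$.

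For the second assertion we deform the adjoint action, as Cairns and Ghys did for $n=3$. Let $A<G$ be the diagonal subgroup and $\mathfrak a^+$ an open Weyl chamber. The open set of matrices in $\fg$ with distinct real eigenvalues is equivariantly diffeomorphic to $G/A\times\mathfrak a^+$. Let $\alpha(a)=\log|a_{11}|$ for $a \in A$. The principal $\BR$-bundle $G/\ker\alpha\to G/A$ is trivial. A trivialization gives a smooth cocycle $c:G\times G/A\to\BR$ with $c(a,eA)=\alpha(a)$.

Choose pairwise disjoint closed balls $B_j\subset\mathfrak a^+$ converging to $0$, and a nontrivial smooth flow $\phi_j^t$ supported in each $B_j$. For $\varepsilon_j>0$, define
$$g*(p,\lambda)=\bigl(gp,\ \phi_j^{\varepsilon_jc(g,p)}\lambda\bigr)\qquad(p\in G/A,\ \lambda\in B_j),$$
and let $g$ act by $\Ad g$ on the rest of $\fg$. This is an action.

The set $\Ad(G)B_j$ is closed in $\fg$. So the $j$th modification differs from the adjoint action by a smooth map $G\times\fg\to\fg$, which vanishes near $G\times\{0\}$ and tends to $0$ in $C^\infty_{\rm loc}$ as $\varepsilon_j\to0$. If the $\varepsilon_j$ decrease fast enough, the sum of these maps converges in $C^\infty_{\rm loc}$. The action $*$ is then smooth, with isotropy representation $\Ad$ at $0$. It has orbits of dimension $n^2-n+1$ arbitrarily close to $0$, whereas adjoint orbits have dimension at most $n^2-n$. So it is not $C^1$-linearizable, and neither is its product with a trivial action.
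\end{proof}

\section{Orbit types and constructions of smooth actions}

For $1\leq k\leq n-1$, let $Q_k<G$ be the stabilizer of $\BR^k=\langle e_1,\dots,e_k\rangle$. Define $\chi_k:Q_k\to\BR^*$ by $\chi_k(q)=\det(q|_{\BR^k})$, and put
$$E_k=\ker\chi_k,\qquad S_k=\SL(k,\BR)\times\SL(n-k,\BR)<E_k.$$
Both groups are connected. Let $\fu_k^+$ be the nilradical of $\fq_k$, and $\fu_k^-=\theta\fu_k^+$. These are irreducible $S_k$-modules, and they are isomorphic only when $k$ and $n-k$ are both at most $2$. We have
$$\fe_k=\fs_k\oplus\fu_k^+=[\fe_k,\fe_k]=[\fq_k,\fq_k],$$
and the normalizer of $\fe_k$ in $G$ is $Q_k$. The only subalgebras containing $\fe_k$ are $\fe_k$, $\fq_k$, and $\fg$.

\subsection{Classification of orbit types}

The following should be compared with \cite[Thm 3.5]{CG} and \cite[Thm 3.1]{Son}.

\begin{lemma}\label{lem:orbits}
A proper subalgebra $\fh\subset\fg$ of codimension at most $2n-3$ is, up to conjugacy and $\theta$, one of the following:
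\begin{enumerate}
\item $\fe_1$ or $\fq_1$;
\item $\fe_2$ or $\fq_2$, with $n\geq4$;
\item the stabilizer of a nondegenerate bivector, with $n=4$;
\item a parabolic subalgebra of codimension $2n-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\fh$ is irreducible on $\BR^n$. Then it is reductive, and its center is zero or spanned by a complex structure. So $\fh\otimes\BC$ is conjugate to the complexified Lie algebra of a closed subgroup of $\SU(n)$. By the classification of maximal subgroups \cite{Dy}, a proper closed connected subgroup of $\SU(n)$ has codimension at least $2n-2$, with the exception of $\SP(2)<\SU(4)$. In that case $\fh\otimes\BC$ fixes a unique line in $\Lambda^2\BC^4$. This line is real and nondegenerate, which gives (3).

It also follows that, for $r\geq2$, a proper subalgebra of $\fsl(r,\BR)$ of codimension at most $r-1$ is the stabilizer of a line or a hyperplane. For $r\geq3$ it is reducible by the above, and the case $r=2$ is elementary.

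We may now assume $\fh\subset\fq_k$ with $k\leq n/2$ and $k(n-k)\leq2n-3$. If $k\geq3$, then $n=6$ and $\fh=\fq_3$, as in (4).

If $k=2$, then $\fh$ has codimension at most one in $\fq_2$. It contains $\fu_2^+$, since otherwise $\fh\cap\fu_2^+$ would be a $\fq_2$-invariant hyperplane in $\fu_2^+$. By Lie's classification of actions on the line, a codimension-one subalgebra of $\BR\oplus\fsl(2,\BR)\oplus\fsl(n-2,\BR)$ is either the semisimple part, or the preimage of a Borel subalgebra of a factor $\fsl(2,\BR)$. This gives (2) or (4).

If $k=1$, then $\fh$ has codimension at most $n-2$ in $\fq_1$. If its projection to $\fsl(n-1,\BR)$ is not onto, the image stabilizes a line or a hyperplane. Then $\fh$ lies in a parabolic subalgebra of codimension $2n-3$, and equals it. If the projection is onto, we may assume $\fs_1\subset\fh$, by the Levi--Malcev theorem. By dimension $\fh\cap\fu_1^+\neq0$, so $\fu_1^+\subset\fh$, and we have (1).
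\end{proof}

The flag varieties corresponding to (4) are $\mathcal F^n_{1,2}$, its dual, $\mathcal F^n_{1,n-1}$, and, for $n=6$, the Grassmannian $\mathrm{Gr}(3,6)$. Here $\mathcal F^n_{i,j}$ is the variety of flags $V_i\subset V_j\subset\BR^n$, with $\dim V_i=i$ and $\dim V_j=j$.

\subsection{Constructions of $G$-actions}\label{subsec:constructions}

Below, $\Sigma$ is a manifold, not necessarily connected, with a smooth $\BR^*$-action. The group $Q_k$ acts on it through $\chi_k$.

\subsubsection{Construction I: bundles over $\RP^{n-1}$ and their blow-downs}
This is a coordinate-free form of the constructions in \cite{U2,FM,Son}. Let $\Sigma$ be closed. Let $F\subset\Sigma$ be a closed hypersurface, possibly empty or disconnected. Assume that $\BR^*$ fixes $F$ pointwise and acts on its normal line bundle $L$ by scalar multiplication. The bundle $L$ need not be trivial.

Let $X$ generate the action of $\BR_{>0}$. It is complete and \emph{Euler-like}: for every function $h$ vanishing on $F$, the function $Xh-h$ vanishes to second order on $F$. For such a field there is a unique embedding $j:L\to\Sigma$ that carries the Euler field to $X$ and induces the identity on $F$ and on its normal bundle \cite[\S2]{BLM}. By uniqueness, $j$ is $\BR^*$-equivariant. Uniqueness also holds locally along $F$, because a smooth germ commuting with fiber dilations is fiberwise linear.

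The map $[g,\ell]\mapsto ge_1\otimes\ell$ identifies $G\times_{Q_1}(L\setminus F)$ with the complement of the zero section in $\BR^n\otimes L$. Using this map and $j$, glue
$$M(\Sigma,F)=\bigl(G\times_{Q_1}(\Sigma\setminus F)\bigr)\cup(\BR^n\otimes L).$$
As a space, this is $G\times_{Q_1}\Sigma$ with $\RP^{n-1}\times F$ collapsed onto $F$, so it is compact and Hausdorff. It is a smooth $G$-manifold of dimension $\dim\Sigma+n-1$, and its fixed set is $F$.

\subsubsection{Construction II: bundles over $\mathrm{Gr}(2,n)$}
For $n\geq5$ and $\Sigma$ closed of dimension $0$ or $1$, take $G\times_{Q_2}\Sigma$, as in \cite{Son}. It has dimension $2n-4+\dim\Sigma$.

\subsubsection{Construction III: level sets of the Pfaffian}
Let $n=4$, and let $\Sigma$ have dimension $0$ or $1$, not necessarily compact. Let $f:\Sigma\to\BR$ be a smooth proper function with $f(\lambda x)=\lambda^{-2}f(x)$. Put
$$P(\Sigma,f)=\{(\omega,x)\in(\Lambda^2\BR^4\setminus\{0\})\times\Sigma\ :\ \Pf\omega=f(x)\}\big/\BR^*,$$
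where $\lambda(\omega,x)=(\lambda^{-1}\omega,\lambda x)$. The Pfaffian is a submersion away from $0$, and $\BR^*$ acts freely and properly. So this is a smooth $G$-manifold of dimension $4+\dim\Sigma$. Normalizing $|\omega|=1$ shows that its compactness is equivalent to the properness of $f$. For $f=0$ we get $G\times_{Q_2}\Sigma$. For $\Sigma=\BR$, with $\lambda x=\lambda^{-2}x$ and $f(x)=x$, we get ${\bf P}(\Lambda^2\BR^4)$.

The group $\SL(4,\BR)$ is locally isomorphic to $\SO(3,3)$. Describing $\SO(p,q)$-actions by a flow and a function is a method of Asoh and Uchida \cite{U3}, used by Lentas \cite{Le} to classify analytic actions.

For later use, put $\omega_t=e_1\wedge e_2+t\,e_3\wedge e_4$, so that $\Pf\omega_t=t$, and let $G_t$ be its stabilizer. Then $G_0=E_2$, and $G_t\cong\SP(4,\BR)$ for $t\neq0$. Each $G_t$ is connected, perfect, and $10$-dimensional, and its fixed vectors in $\Lambda^2\BR^4$ form the line $\BR\omega_t$. The orbit $G\omega_t$ consists of all nonzero bivectors of Pfaffian $t$. For $l\in Q_2$ block diagonal, with $\chi_2(l)=\lambda$, we have
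\begin{equation}\label{eq:levi}
l\,\omega_t=\lambda\,\omega_{\lambda^{-2}t}.
\end{equation}

\begin{prop}\label{prop:unique}
Two actions from the same construction are equivariantly diffeomorphic if and only if their data $(\Sigma,F)$, $\Sigma$, or $(\Sigma,f)$ are isomorphic by an $\BR^*$-equivariant diffeomorphism.
\end{prop}

\begin{proof}
The constructions involve no choices, so it suffices to recover the data from the action. In I and II, $\Sigma$ is the fixed set of $E_1$ or $E_2$, respectively, and $F$ is the fixed set of $G$. In III, the embedding $x\mapsto[\omega_{f(x)},x]$ identifies $\Sigma$ with the set of points fixed by some $G_t$, and then $t=f(x)$. In each case the $\BR^*$-action is induced by the block diagonal subgroup of $Q_1$ or $Q_2$.
\end{proof}

\section{Classification of smooth $G$-actions}

Throughout this section, $G$ acts smoothly and nontrivially on a closed connected $m$-manifold $M$. By Lemma \ref{lem:formal}, each component of the fixed set $M^{S_k}$ is a closed submanifold, with tangent space $(T_xM)^{S_k}$ at $x$. The phrase \emph{up to $\theta$} means after possibly composing the action with $\theta$.

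\subsection{Fixed submanifolds}

\begin{lemma}\label{lem:embedding}
Let $\Sigma'\subset M$ be a $Q_k$-invariant submanifold of codimension $k(n-k)$, fixed pointwise by $E_k$ and containing no $G$-fixed point. Then the map $G\times_{Q_k}\Sigma'\to M$, $[g,x]\mapsto gx$, is an open embedding.
\end{lemma}

\begin{proof}
For $x\in\Sigma'$, the stabilizer algebra is $\fe_k$ or $\fq_k$. So $\fu_k^-$ injects into $T_xM$. Its image is a nontrivial irreducible $S_k$-module, and is therefore complementary to $T_x\Sigma'$. Thus the map is a local diffeomorphism. If $gx=x'$ with $x,x'\in\Sigma'$, then $g$ normalizes $\fe_k=[\fg_x,\fg_x]=[\fg_{x'},\fg_{x'}]$, so $g\in Q_k$. This proves injectivity.
\end{proof}

The next proposition holds in every dimension.

\begin{prop}\label{prop:typeI}
Suppose that $S_1$ fixes a point $x$, and that the nontrivial part of the $S_1$-module $T_xM$ has dimension $n-1$. Then, up to $\theta$, the action comes from Construction I.
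\end{prop}

\begin{proof}
Let $\Sigma_0$ be the component of $M^{S_1}$ through $x$. It has codimension $n-1$, so the hypothesis holds at every $y\in\Sigma_0$. The $S_1$-equivariant evaluation map $\fu_1^+\oplus\fu_1^-\to T_yM$ therefore has nonzero kernel.

We claim that this kernel contains $\fu_1^+$ or $\fu_1^-$. For $n\geq4$ this is clear, since the two modules are not isomorphic. For $n=3$, the only other possibility is that the kernel is the graph of an isomorphism $\fu_1^-\to\fu_1^+$. The bracket of two independent elements of such a graph is block diagonal, with nonzero $(1,1)$-entry. So $\fg_y$ contains $\operatorname{diag}(2,-1,-1)$, which separates $\fu_1^+$ from $\fu_1^-$, a contradiction.

Thus each $y\in\Sigma_0$ is fixed by $E_1$ or by $\theta E_1$. If it is fixed by both, it is fixed by $G$. In that case $\iota(T_yM)=1$, as one sees by computing on $\fs_1$. So $T_yM$ is the sum of a trivial module and either $\BR^n$ or its dual. The only closed orbits in such a module are points, so it is admissible, and Theorem \ref{thm:criterion} linearizes the action at $y$.

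Call $y\in\Sigma_0$ \emph{positive} if it is fixed by $E_1$ but not by $G$, or if it is fixed by $G$ and $T_yM$ contains $\BR^n$. Define \emph{negative} points using $\theta E_1$ and the dual of $\BR^n$. Each point is of exactly one kind, and both conditions are open. Indeed, away from $G$-fixed points this holds because not being fixed by a subgroup is an open condition. At a $G$-fixed point it can be read off from the linearization. So, up to $\theta$, all points of $\Sigma_0$ are positive.

Put $\Sigma=Q_1\Sigma_0$ and $F=\Sigma\cap M^G$. Then $\Sigma$ is a union of one or two components of $M^{S_1}$, and $Q_1$ acts on it through $\chi_1$. Near a point of $F$, take a linearizing parametrization $\psi$ by a small ball in $\BR^n\times\BR^{m-n}$. It is $K$-equivariant, and under it $\Sigma$ and $F$ correspond to $\BR e_1\times\BR^{m-n}$ and $\{0\}\times\BR^{m-n}$. Hence $(\Sigma,F)$ satisfies the conditions of Construction I.

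Define $\Theta:M(\Sigma,F)\to M$ to be the inclusion on $F$, and the map of Lemma \ref{lem:embedding} for $\Sigma'=\Sigma\setminus F$ elsewhere. It is equivariant and injective, and it is a local diffeomorphism off $F$. By the local uniqueness of $j$, in a suitable local trivialization of $L$ we have $j(t,z)=\psi(te_1,z)$. Therefore, in the corresponding trivialization of $\BR^n\otimes L$,
$$\Theta(t\,ke_1,z)=k\,\psi(te_1,z)=\psi(t\,ke_1,z)\qquad(k\in K).$$
So $\Theta=\psi$ near the given point, and $\Theta$ is a local diffeomorphism everywhere. Its source is compact and $M$ is connected, so it is a diffeomorphism.
\end{proof}

\subsection{Actions without $G$-fixed points}

\begin{thm}\label{thm:nofixed}
Suppose that $m\leq2n-3$ and that $G$ has no fixed point. Then, up to $\theta$, one of the following holds:
\begin{enumerate}
\item $M=G\times_{Q_1}\Sigma$, as in Construction I with $F=\emptyset$;
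\item $n\geq5$ and $M=G\times_{Q_2}\Sigma$, as in Construction II;
\item $n=4$ and $M=P(\Sigma,f)$, as in Construction III;
\item $m=2n-3$ and $M$ is a finite equivariant cover of $\mathcal F^n_{1,2}$, of $\mathcal F^n_{1,n-1}$, or, for $n=6$, of $\mathrm{Gr}(3,6)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:orbits} to the stabilizer algebras. If one of them is parabolic of codimension $2n-3$, its orbit is compact and open, and (4) holds. Suppose that, up to $\theta$, some $\fg_x$ is $\fe_1$ or $\fq_1$. Then $T_xM$ contains $\fu_1^-$, with a complement of dimension at most $n-2$. The group $S_1$ acts trivially on this complement, and Proposition \ref{prop:typeI} gives (1). We may therefore assume that $n\geq4$, and that only cases (2) and (3) of the lemma occur.

Let $n\geq5$. Up to $\theta$, some $\fg_x$ is $\fe_2$ or $\fq_2$. Since $m\leq\dim\fu_2^-+1$, the $S_2$-module $T_xM$ is the sum of $\fu_2^-$ and a trivial module. Let $\Sigma_0$ be the component of $M^{S_2}$ through $x$. In a continuous family of representations of a semisimple group, the isomorphism type is locally constant. So $T_yM\cong T_xM$ for all $y\in\Sigma_0$. As $\fu_2^+\not\cong\fu_2^-$, the evaluation map $\fu_2^+\to T_yM$ is zero, and $E_2$ fixes $\Sigma_0$ pointwise. Lemma \ref{lem:embedding}, applied to the closed manifold $\Sigma=Q_2\Sigma_0$, gives (2).

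Let $n=4$. Every stabilizer algebra is now conjugate to $\fq_2$ or to some $\fg_t=\operatorname{Lie}G_t$. Let $\Sigma\subset M^{S_2}$ be the set of points fixed by some $G_t$. It meets every orbit. If $G_t$ fixes $x$, then $[\fg_x,\fg_x]=\fg_t$ by dimension, so $t$ is determined by $x$. Call it $f(x)$. By \eqref{eq:levi}, the block diagonal subgroup induces an $\BR^*$-action on $\Sigma$, and $f(\lambda x)=\lambda^{-2}f(x)$.

We check that $\Sigma$ is open in $M^{S_2}$ and that $f$ is smooth. The $S_2$-module $\fu_2^+$ is absolutely irreducible, and there is an isomorphism $J:\fu_2^+\to\fu_2^-$ of $S_2$-modules such that
$$\fg_t=\fs_2\oplus\{A+tJA\ :\ A\in\fu_2^+\}.$$
At $x\in\Sigma$, evaluation maps $\fu_2^-$ isomorphically onto the nontrivial part of $T_xM$, because $m\leq5$. The same then holds at nearby points $y\in M^{S_2}$. So the kernel of $\fu_2^+\oplus\fu_2^-\to T_yM$ is the graph of an equivariant map $\fu_2^+\to\fu_2^-$ depending smoothly on $y$. This map has the form $t(y)J$. Hence $y\in\Sigma$, and $f(y)=t(y)$ is smooth. We also see that $\dim\Sigma=m-4$.

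Form $P(\Sigma,f)$, without yet knowing that $f$ is proper, and define
$$\Theta:P(\Sigma,f)\to M,\qquad \Theta[g\,\omega_{f(x)},x]=gx.$$
This is well defined, by \eqref{eq:levi} and because $G_{f(x)}$ fixes $x$. It is smooth, because $(g,x)\mapsto[g\,\omega_{f(x)},x]$ is a surjective submersion from $G\times\Sigma$. It is onto, and it is a local diffeomorphism because $T_xM=\fu_2^-x\oplus T_x\Sigma$.

For injectivity, suppose $gx=x'$ with $x,x'\in\Sigma$. Then $g$ conjugates $\fg_{f(x)}$ to $\fg_{f(x')}$, so $g\,\omega_{f(x)}=\lambda\,\omega_{f(x')}$ for some $\lambda\in\BR^*$. Thus
$$[g\,\omega_{f(x)},x]=[\omega_{f(x')},\lambda x].$$
Applying $\Theta$ gives $x'=\lambda x$, so this point is $[\omega_{f(x')},x']$, as required. Hence $\Theta$ is a diffeomorphism. Since $M$ is compact, $f$ is proper, and (3) holds.
\end{proof}

\subsection{Actions with $G$-fixed points}

\begin{thm}\label{thm:fixed}
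Suppose that $G$ fixes a point $x$, and that $m\leq2n-1$ if $n\neq4$, or $m\leq5$ if $n=4$. Then, up to $\theta$, $M$ is equivariantly diffeomorphic to $M(\Sigma,F)$, as in Construction I, with $\dim\Sigma=m-n+1$ and $F\neq\emptyset$.

The same conclusion holds for every $m$, provided that $T_xM$ is the sum of a trivial module and either $\BR^n$ or its dual.
\end{thm}

\begin{proof}
The isotropy representation at $x$ is nontrivial. Otherwise $K$, which preserves a Riemannian metric, would act trivially on $M$, and so would $G$. By the table in Section \ref{subsec:bound}, a nontrivial irreducible module other than $\BR^n$ and its dual has dimension at least $2n$ if $n\neq4$, and at least $6$ if $n=4$. So the hypothesis of the first statement implies that of the second. Under the latter, the nontrivial part of $T_xM$ as an $S_1$-module has dimension $n-1$, and Proposition \ref{prop:typeI} applies.
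\end{proof}

\begin{rem}\label{rem:sharp}
Neither dimension bound can be raised without adding new families. The diagonal action on $\RP^{n-1}\times\RP^{n-1}$ has no fixed point, is not transitive, and has an orbit of dimension $2n-2$. No such orbit occurs in Constructions I--III. The action on $\RP^n\times\RP^n$ has a fixed point and an orbit of dimension greater than $n$, and so does the action of $\SL(4,\BR)$ on ${\bf P}(\Lambda^2\BR^4\oplus\BR)$. In Construction I, all orbits have dimension at most $n$.
\end{rem}

\begin{rem}
The theorems also cover connected groups locally isomorphic to $G$. Let the universal cover $\widetilde G$ act, and let $Z\cong{\bf Z}_2$ be the kernel of $\widetilde G\to G$. If there is a fixed point, then $Z$ acts trivially on the tangent space there, hence on $M$. Suppose instead that $m\leq2n-3$. Every algebra in Lemma \ref{lem:orbits}, except the Borel subalgebra of $\fsl(3,\BR)$, contains a conjugate of the block subalgebra $\fsl(2,\BR)$. The corresponding connected subgroup of $\widetilde G$ contains $Z$. So the only action that does not factor through $G$ is the transitive one on the universal cover ${\bf S}^3$ of $\mathcal F^3_{1,2}$, which appears in \cite{FM}.
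\end{rem}

\end{document}
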